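# Rank, degree and Heegaard genus for $\pi_1$-surjective maps of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a $\pi_1$-surjective map of degree zero from a closed aspherical Seifert manifold to an arbitrary closed aspherical 3-manifold either factors through the base surface or roughly halves the rank of $\pi_1$. This strengthens a theorem of Reid, Wang and Zhou. We also construct degree one maps between closed hyperbolic 3-manifolds which raise the Heegaard genus by arbitrarily large amounts.

## Section 1. Introduction and some examples

All 3-manifolds are compact, connected and orientable. A map is *$\pi_1$-surjective* if it induces an epimorphism of fundamental groups. We write $r(M)$ for the rank of $\pi_1(M)$, $g(M)$ for the Heegaard genus of $M$, and $\Sigma_g$ for the closed orientable surface of genus $g$. Geometrization is used freely.

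Degree one maps are $\pi_1$-surjective, but so are many maps of degree zero. Reid, Wang and Zhou asked whether the latter must lower the rank.

**Question 1.1** ([RWZ, Question 1.5], surjective case). *Suppose $f:M\to N$ is a $\pi_1$-surjective map of closed aspherical 3-manifolds and $r(M)=r(N)$. Must $\deg f\neq0$?*

Their main theorem [RWZ, Theorem 2.1] gives a positive answer when $M$ and $N$ are both Seifert manifolds with orientable base orbifolds. In general the answer is negative. Counterexamples are due to González-Acuña and Ramírez, and to Ohtsuki, Riley and Sakuma, whose manifolds are hyperbolic of rank two; see [ORS, §8]. Recently Boileau, Kitano and Nozaki showed that a Seifert manifold over $S^2(2,3,3,3,3)$ has no $\pi_1$-surjective map of degree zero to any closed aspherical 3-manifold [BKN, Proposition 6.1].

Three examples indicate how far the theorem of [RWZ] can be extended. The first shows how much rank can survive a map of degree zero which does not kill the fiber.

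**Example 1.2.** Map $\Sigma_{2g}$ onto a bouquet of $2g$ circles, inducing an epimorphism on $\pi_1$, and identify the bouquet with the 1-skeleton of $\Sigma_g$. The product with the identity of $S^1$ is a $\pi_1$-surjective map $M=\Sigma_{2g}\times S^1\to N=\Sigma_g\times S^1$ of degree zero, and $r(M)=2r(N)-1$. $\square$

The second shows that the theorem fails if the domain may have a non-orientable base. The extension announced in [RWZ, Remark 2.4] therefore needs an exception.

**Example 1.3.** Let $M$ be the circle bundle over $F=\#_4\mathbb RP^2$, and $N$ the Seifert manifold over $S^2(2,2,2,2,2)$, with groups
$$\pi_1(M)=\langle v_1,\dots,v_4,h\mid v_ihv_i^{-1}=h^{-1},\ v_1^2v_2^2v_3^2v_4^2=h\rangle,$$
$$\pi_1(N)=\langle q_1,\dots,q_5,t\mid q_1^2=q_3^2=q_5^2=t,\ q_2^2=q_4^2=t^{-1},\ q_1\cdots q_5=1\rangle .$$
Each group has four generators and maps onto $\mathbb Z_2^4$, so each has rank four. The epimorphism $v_i\mapsto q_i$, $h\mapsto1$ factors through $\pi_1(F)$, so it has degree zero. $\square$

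The third shows that the domain cannot be a general graph manifold.

**Example 1.4.** Let $E$ be the Seifert manifold over $D^2(3,3)$ with group $\langle s,u\mid s^3=u^3\rangle$ and peripheral basis $s^3$, $\mu=u^{-1}s$. Form $M$ from two copies of $E$ by the gluing $\mu_1=\mu_2=s_1^3s_2^3$. Then $s_1,s_2$ generate $\pi_1(M)$, and killing $\mu_1$ gives $\langle s_1,s_2\mid s_1^3s_2^3\rangle\cong\pi_1(E)$. Let $N$ be a Dehn filling of $E$ with base $S^2(3,3,m)$, $m\ge3$. We obtain a $\pi_1$-surjective map $M\to E\to N$ of degree zero, and $r(M)=r(N)=2$. $\square$

Our first main result, Theorem 2.1, treats every closed aspherical Seifert domain and every closed aspherical target. It says that a $\pi_1$-surjective map of degree zero either factors through the surface underlying the base, or satisfies the sharp inequality
$$r(M)\ge 2r(N)-1 .$$
Hence Question 1.1 has a positive answer for *all* targets whenever $M$ has larger rank than that surface, for instance whenever $M$ has at least two singular fibers (Theorem 2.2). For non-orientable bases we determine exactly which domains give a positive answer (Proposition 3.1). For orientable bases one family is only partly settled (Remark 2.5).

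The same paper asks whether an epimorphism between the groups of closed aspherical 3-manifolds can raise the Heegaard genus [RWZ, Question 1.6(B)]. For degree one maps this is an old conjecture, which implies the Poincaré conjecture.

**Conjecture 1.5** (see [L3, Conjecture 1.1]). *If there is a degree one map $M\to N$ between closed 3-manifolds, then $g(M)\ge g(N)$.*

Boileau and Wang studied it for small manifolds [BW2]. Li proved it for maps which pinch the exterior of a knot in a homology sphere to a solid torus [L3]. Our second main result, Theorem 4.1, is that **Conjecture 1.5 is false**, even when both manifolds are hyperbolic.

## Section 2. $\pi_1$-surjective maps from aspherical Seifert manifolds

In this section $M$ is a closed aspherical Seifert manifold with a fixed fibration. Its base orbifold $O$ has $n$ cone points and underlying surface $F$, which may be non-orientable. Put $k=2-\chi(F)$. This is the rank of $\pi_1(F)$, so $r(M)\ge k$. Let $e(M)$ be the rational Euler number. See [Sc] for background.

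**Theorem 2.1.** *Let $N$ be any closed aspherical 3-manifold, and let $f:M\to N$ be $\pi_1$-surjective of degree zero. Then one of the following holds.*

*(i) $f_*$ factors through $\pi_1(M)\to\pi_1(F)$. In this case $r(N)\le k$ and $k\ge3$.*

*(ii) $N$ is a Seifert manifold, $e(M)=0$, and $r(M)\ge2r(N)-1$.*

So if $k\le2$ and $e(M)\ne0$ there is no such map, whatever the ranks. This contains the result of [BKN] quoted above, because the base $S^2(2,3,3,3,3)$ forces $e(M)\neq0$.

**Theorem 2.2.** *Let $N$ be a closed aspherical 3-manifold with $r(N)=r(M)$. Every $\pi_1$-surjective map $M\to N$ has non-zero degree in each of the following cases.*

*(a) $r(M)>k$ or $k\le2$. This holds in particular if $n\ge2$.*

*(b) $F$ is orientable and $N$ is any Seifert manifold.*

*(c) $F$ is orientable and $r(N)=\dim H_1(N;\mathbb Z_p)$ for some prime $p$.*

The proofs use two lemmas. Write $\Gamma=\pi_1(O)$, and let $\varepsilon:\Gamma\to\{\pm1\}$ be the orientation character. Call $O$ *exceptional* if $F=S^2$, $n$ is even, one cone order is odd, and all the others are $2$.

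**Lemma 2.3.** *If $n\ge1$ and $O$ is not exceptional, then $\operatorname{rank}\Gamma\ge k+n-1$.*

*Proof.* For orientable $F$ this is [ZVC, Theorem 4.16.1]. Otherwise the orientation double cover has genus $k-1$ and $2n$ cone points. Their orders occur in pairs, so the cover is not exceptional, and its group has rank at least $2k+2n-3$. By Schreier's formula this rank is at most $2\operatorname{rank}\Gamma-1$. $\square$

The next lemma is an orbifold form of Kneser's theorem on degree zero maps of surfaces (compare [E]). It plays the role of the squeezing and counting argument in Steps (2) and (3) of [RWZ].

**Lemma 2.4.** *Let $O'$ be a closed 2-orbifold with $\chi(O')\le0$ whose only singularities are cone points. Let $\Gamma'$ be its group and $\varepsilon'$ its orientation character. Suppose $\phi:\Gamma\to\Gamma'$ satisfies $\varepsilon'\phi=\varepsilon$ and induces zero from $H_2(\Gamma;\mathbb Q^{\varepsilon})$ to $H_2(\Gamma';\mathbb Q^{\varepsilon'})$. Then $\phi(\Gamma)$ is generated by $a$ elements together with $b$ finite cyclic groups, where*
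$$2a\le k,\qquad 2(a+b)\le k+n .$$

*Proof.* Orient the universal covers $P$ and $P'$ of $O$ and $O'$. They are planes. Choose a bouquet of circles $L\subset O'$ with vertex $y$, missing the cone points, such that each complementary region is an open disc with at most one cone point. The preimage of $L$ cuts $P'$ into polygons. Each polygon has finite cyclic stabilizer, and each open edge has trivial stabilizer.

Finite subgroups of $\Gamma'$ have fixed points and $P'$ is contractible. So there is a $\phi$-equivariant map $\tilde u:P\to P'$. We may assume that the induced map $u:O\to O'$ is transverse to $y$ and to $L$, and sends no cone point into $L$. Then $K=u^{-1}(L)$ is a disjoint union of circles and a finite graph with vertex set $u^{-1}(y)$.

Give each vertex the sign of the local degree of $\tilde u$ at a lift. This is well defined since $\varepsilon'\phi=\varepsilon$, and the hypothesis on $H_2$ says that the signs sum to zero. Choose $u$ to minimize first the number of vertices and then the number of circles. We claim that there are no vertices.

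A lifted edge of $K$ maps to a path in a lifted edge of $L$. Either this path runs from one end to the other, or it returns to the end where it started. By transversality the two signs agree in the first case and differ in the second. In the second case, a small disc neighborhood $D$ of the closed edge is mapped into a disc containing a single lift $\tilde y$ of $y$, and $\tilde u(\partial D)$ has winding number zero about $\tilde y$. We can then redefine $\tilde u$ on $D$, and equivariantly on its translates, to remove both vertices. By minimality only the first case occurs. In particular the sign is constant on each component of the graph.

Suppose there are vertices, so that both signs occur. Let $K_+$ be the union of the positive components. Since $F$ is connected, some region $R$ of $F-K$ abuts both $K_+$ and $K-K_+$. Take an embedded arc $\beta$ across $R$, missing the cone points, from a non-vertex point of $K-K_+$ to a boundary circuit $c$ of $R$ in $K_+$. A lift of $\beta$ maps into one polygon.

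By the previous paragraph, successive edges of the corresponding lift of $c$ run along successive sides of this polygon, so they visit every side. Drag the end of $\beta$ along $c$, spiralling in a collar if necessary, until both ends of the lift map to the same side. The image of the lift is now homotopic, within the polygon, into that side. A homotopy of $u$ supported near $\beta$ therefore changes $K$ by band surgery along $\beta$ and creates no vertices.

If $\beta$ starts on a circle, this reduces the number of circles. Otherwise it produces an edge with ends of opposite signs, and two vertices can be removed as before. Both contradict minimality, and the claim follows.

Thus $K$ consists of two-sided circles, each killed by $\phi$, and the group of each complementary region has finite cyclic image. Cut $O$ along $K$ and cap off with discs. We get closed orbifolds $O_i$, with invariants $k_i$ and $n_i$. If $a$ is the first Betti number of the graph dual to $K$, then $\phi$ factors through the free product of the groups $\pi_1(O_i)$ and a free group of rank $a$. Counting Euler characteristics and cone points gives
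$$k=2a+\sum k_i,\qquad n=\sum n_i .$$

Let $b$ be the number of groups $\pi_1(O_i)$ with non-trivial image. Finite subgroups of $\Gamma'$ preserve orientation, so each such $O_i$ is orientable. It is not a sphere with at most one cone point, so $k_i+n_i\ge2$. Both inequalities follow. $\square$

*Proof of Theorem 2.1.* Let $h$ be the class of a regular fiber of $M$. There are three steps.

**Step (1).** *If $f_*(h)=1$, then (i) holds.*

The group $\pi_1(N)$ is torsion free, so $f_*$ also kills the singular fibers and factors through $\pi_1(F)$. If $k\le2$, then $\pi_1(F)$ is virtually $\mathbb Z^j$ with $j\le2$. Such a group cannot map onto the group of a closed aspherical 3-manifold.

From now on assume $f_*(h)\ne1$.

**Step (2).** *$N$ is Seifert, the induced homomorphism of base groups has degree zero, and $e(M)=0$.*

The element $f_*(h)$ generates an infinite cyclic normal subgroup of $\pi_1(N)$. A closed irreducible 3-manifold whose group has such a subgroup is Seifert [CJ], [G].

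We can choose the fibration of $N$, with regular fiber $t$, so that $f_*(h)=t^{\ell}$ for some $\ell\neq0$. Indeed, $f_*(h)$ is centralized by a subgroup of index at most two. If $N$ is not flat, every such element lies in the fiber subgroup. If $N$ is flat, $f_*(h)$ is a translation, and we fiber $N$ by the lines parallel to it.

Let $\Gamma'=\pi_1(N)/\langle t\rangle$, and let $\phi:\Gamma\to\Gamma'$ be the induced epimorphism. As $M$ and $N$ are orientable, the orientation characters of the bases are the conjugation actions on the fibers. Hence $\varepsilon'\phi=\varepsilon$. The Hochschild–Serre spectral sequence gives natural isomorphisms
$$H_3(M;\mathbb Q)\cong H_2(\Gamma;\mathbb Q^{\varepsilon}),\qquad H_3(N;\mathbb Q)\cong H_2(\Gamma';\mathbb Q^{\varepsilon'}),$$
under which $f_*$ becomes $\ell\phi_*$. So $\phi_*=0$ on these groups, and dually $\phi^*=0$ on $H^2(\Gamma';\mathbb Q^{\varepsilon'})$. Viewing Euler numbers as rational extension classes, we get $\ell\, e(M)=\phi^*e(N)=0$.

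**Step (3).** *$r(M)\ge 2r(N)-1$.*

Apply Lemma 2.4. The preimage in $\pi_1(N)$ of a finite subgroup of $\Gamma'$ is torsion free and contains $\langle t\rangle$ with finite index, so it is cyclic. Therefore $r(N)\le a+\max(b,1)$, and
$$2r(N)\le k+\max(n,2).$$

It remains to show that $r(M)\ge k+\max(n,2)-1$. Up to sign and an integer, $e(M)$ is the sum of the reduced fractions $\beta_i/\alpha_i$ attached to the singular fibers. Since $e(M)=0$, we have $n\ne1$, and $O$ is not exceptional. If $n\ge2$, Lemma 2.3 gives the bound. If $n=0$, then $M$ is a circle bundle with a section, and $r(M)\ge\dim H_1(M;\mathbb Z_2)=k+1$. $\square$

*Proof of Theorem 2.2.* Suppose the degree is zero. Since $r(N)\ge2$, alternative (ii) of Theorem 2.1 is impossible. So $\pi_1(F)$ maps onto $\pi_1(N)$, and $r(N)=r(M)=k\ge3$. This proves (a), whose last sentence follows from Lemma 2.3. In the other cases $F=\Sigma_g$ with $g\ge2$, and $r(N)=2g$.

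(b) If $\pi_1(\Sigma_j)$ maps onto the group of a closed aspherical Seifert manifold $N'$ with orientable base, then
$$r(N')\le2j-1.\tag{$*$}$$
Otherwise $r(N')=2j$. The circle bundle of Euler number one over $\Sigma_j$ also has rank $2j$, and mapping it to $N'$ through $\Sigma_j$ contradicts [RWZ, Theorem 2.1].

So we may assume that the base of $N$ has underlying surface $F'=\#_{k'}\mathbb RP^2$ and $n'$ cone points. As in Step (3), the standard presentation gives $r(N)\le k'+\max(n'-1,1)$.

Suppose $n'\ge2$. Let $N'$ be the double cover of $N$ which orients the base. Its group is a quotient of $\pi_1(\Sigma_{2g-1})$. Lemma 2.3 and $(*)$ give $2k'+2n'-3\le4g-3$. Hence $r(N)\le2g-1$, a contradiction.

Suppose $n'\le1$. Then $F'$ is aspherical and there is a $\pi_1$-surjective map $\Sigma_g\to F'$. With $\mathbb Z_2$ coefficients, some class in $H^1(F')$ has non-zero square, whereas all squares vanish on $\Sigma_g$. So the map is zero on $H^2$, and $H^1(F')$ embeds as an isotropic subspace of $H^1(\Sigma_g)$. Thus $k'\le g$ and $r(N)\le g+1<2g$, again a contradiction.

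(c) Use $\mathbb Z_p$ coefficients. The map $\Sigma_g\to N$ is injective on $H^1$, hence bijective. Let $\alpha\in H^1(N)$ be Poincaré dual to the image of $[\Sigma_g]$. The form $(\beta,\gamma)\mapsto\langle\alpha\beta\gamma,[N]\rangle$ is the cup product form of $\Sigma_g$, so it is non-degenerate, and $\alpha\neq0$. But $\alpha$ lifts to an integral class, so it is pulled back from a circle and $\alpha^2=0$. Thus $\alpha$ lies in the radical of the form, a contradiction. $\square$

**Remark 2.5.** Theorem 2.2(a) and Proposition 3.1 below settle Question 1.1 for every Seifert domain except those with $F=\Sigma_g$, $g\ge2$, and $r(M)=2g$. These have at most one singular fiber and $H_1(M)\cong\mathbb Z^{2g}$. For them the issue is exactly whether $\pi_1(\Sigma_g)$ can map onto a closed aspherical 3-manifold group of rank $2g$. We have not decided this beyond cases (b) and (c). Nor do we treat the finite index version of [RWZ, Question 1.5].

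## Section 3. Hyperbolic targets and hyperbolic domains

The first proposition shows that Theorem 2.2(a) is optimal for non-orientable bases. The second is needed in Section 4.

**Proposition 3.1.** *In the notation of Section 2, suppose $F$ is non-orientable and $r(M)=k\ge3$. Then $M$ has a $\pi_1$-surjective map of degree zero to a closed hyperbolic 3-manifold of the same rank.*

**Proposition 3.2.** *Let $M$ be any closed 3-manifold with a Heegaard splitting of genus $m\ge1$. There is a degree one map $M'\to M$ with $M'$ closed hyperbolic and $g(M')\le m+1$.*

Let $\Sigma$ be a closed orientable surface of genus at least two, and $\mathcal{PML}$ its space of projective measured laminations [FLP]. For a handlebody $H$ bounded by $\Sigma$, let $\Lambda(H)\subset\mathcal{PML}$ be the closure of the set of meridians. Write $\psi H$ for the handlebody whose meridians are the $\psi$-images of those of $H$.

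Let $T_c$ be the Dehn twist about a curve $c$. If $\lambda$ crosses $c$, then $T_c^j\lambda\to c$ in $\mathcal{PML}$. So conjugating a pseudo-Anosov map by a high power of $T_c$ puts both of its fixed points near $c$.

The following argument is from [H], where it builds on ideas of Kobayashi and Luo.

**Lemma 3.3.** *For $i=1,2$, let $H_i$ be a handlebody bounded by $\Sigma$, and $\psi_i$ a pseudo-Anosov map whose repelling point is outside $\Lambda(H_i)$. If the attracting points $\lambda_1,\lambda_2$ are distinct, then $\psi_1^jH_1\cup_\Sigma\psi_2^jH_2$ is hyperbolic for large $j$.*

*Proof.* By [H] and geometrization, it suffices to show that the splitting has distance at least three. Otherwise, for infinitely many $j$, some essential curve $c_j$ misses a meridian $a_j$ of $\psi_1^jH_1$ and a meridian $b_j$ of $\psi_2^jH_2$. North–south dynamics gives $a_j\to\lambda_1$ and $b_j\to\lambda_2$. A limit point of the $c_j$ then has intersection number zero with both $\lambda_i$. These laminations are filling and uniquely ergodic, so the limit point equals both of them, a contradiction. $\square$

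**Lemma 3.4.** *Let $H$ be the boundary sum of a handlebody $H'$ of genus $m\ge1$ and a solid torus with core $x$. Some essential simple closed curve $c\subset\partial H$ lies outside $\Lambda(H)$ and represents an element of the normal closure of $x$ in $\pi_1(H)$.*

*Proof.* Regard $H'$ as an $I$-bundle over a non-orientable surface with one boundary component. This exhibits a simple curve on $\partial H'$ representing $v=x_1^2\cdots x_m^2$ in a basis of $\pi_1(H')$. Band this curve to a meridian of the solid torus, so that the result meets a longitude once. Let $c$ be the boundary of a regular neighborhood of these two curves. For suitable base paths and orientation, $c$ represents $xvx^{-1}v^{-1}$.

The Whitehead graph of this word contains the path $x_1,x_1^{-1},x_2,\dots,x_m,x_m^{-1}$, and each of $x,x^{-1}$ is joined to both ends of that path. So it is connected and has no cut vertex. By Whitehead's lemma [St], the word lies in no proper free factor. Hence $c$ meets every meridian of $H$.

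Choose a meridian $d$ minimizing $i(c,d)$. Suppose meridians $d_j$ converge to $c$ in $\mathcal{PML}$, and realize all curves as geodesics. Every Hausdorff limit of the $d_j$ contains $c$. So for large $j$, in the surface cut along $d$, each arc of $c$ is parallel to an arc of $d_j$.

An outermost arc argument in the disc bounded by $d_j$ gives an arc $\omega$ of $d_j$ in the cut surface such that surgery of $d$ along $\omega$ yields two meridians $d'$ and $d''$. Since $d_j$ is simple, $\omega$ can be properly isotoped off $c$. Then $i(c,d')+i(c,d'')\le i(c,d)$. Both terms on the left are positive, contradicting the choice of $d$. $\square$

*Proof of Proposition 3.1.* The manifold $\#_k\mathbb RP^3$ contains $F=\#_k\mathbb RP^2$. It is the union of the twisted $I$-bundle $J$ over $F$ and a handlebody $H$ of genus $k-1$. Let $\tau$ be the covering involution of $\Sigma=\partial J$ over $F$. It reverses orientation.

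Some curve outside $\Lambda(H)$ is moved by $\tau$. To see this, take $c\notin\Lambda(H)$ from Lemma 3.4 and a curve $b$ crossing it. The curves $b_j=T_c^jb$ lie outside $\Lambda(H)$ for large $j$. If $\tau$ fixes both $c$ and $b_j$, it sends $b_{j+1}$ to $b_{j-1}\neq b_{j+1}$.

Choose a pseudo-Anosov map $\psi$ whose fixed points are so close to such a curve that they lie outside $\Lambda(H)$ and are moved by $\tau$. Passing to a power, assume $\psi$ acts trivially on $H_1(\Sigma;\mathbb Z_2)$. Put $N_j=J\cup\psi^jH$. Then $\pi_1(F)$ maps onto $\pi_1(N_j)$, and
$$H_1(N_j;\mathbb Z_2)\cong H_1(N_0;\mathbb Z_2)\cong\mathbb Z_2^k .$$
So $r(N_j)=k$.

The manifold $N_j$ is double covered by $\psi^jH\cup(\tau\psi\tau^{-1})^j(\tau H)$. For large $j$ this cover is hyperbolic by Lemma 3.3, and hence so is $N_j$. The composition $M\to F\to N_j$ is the required map. $\square$

To compute degrees, fix a volume form of total volume one on the closed target. For a piecewise smooth map $f$ from a compact oriented 3-manifold, let $\operatorname{vol}(f)$ be the integral of the pulled back form. This is additive, is unchanged by homotopy relative to the boundary, and equals $\deg f$ when the domain is closed.

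The next proof combines two known ideas. Surgery on null-homotopic curves produces degree one maps [BW1], and one stabilization gives access to splittings of high distance [MMS].

*Proof of Proposition 3.2.* Stabilize once, obtaining $M=H_1\cup_\Sigma H_2$. Each $H_i$ has a solid torus summand whose core is null-homotopic in $M$. By Lemma 3.4 there are curves $c_i\notin\Lambda(H_i)$ which are null-homotopic in $M$.

Let $\iota:\Sigma\to M$ be the inclusion. Let $\mathcal G$ be the group of orientation preserving mapping classes $\psi$ such that $\iota$ and $\iota\psi$ are joined by a homotopy of volume zero.

If $c$ is null-homotopic in $M$, then $T_c\in\mathcal G$. Indeed, homotope $\iota$ to a map $\iota'$ which is constant on an annulus supporting $T_c$, so that $\iota'T_c=\iota'$. Follow this homotopy by its reverse precomposed with $T_c$. The two volumes cancel.

Twisting in opposite directions about two meridians of $H_1$ which fill $\Sigma$ gives a pseudo-Anosov element of $\mathcal G$. Conjugating it by high powers of $T_{c_i}$ gives $\psi_i\in\mathcal G$ with both fixed points outside $\Lambda(H_i)$. After inverting $\psi_2$ if necessary, the attracting points differ. By Lemma 3.3, $M'=\psi_1^jH_1\cup\psi_2^jH_2$ is hyperbolic for large $j$.

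Map the two handlebodies of $M'$ identically onto $H_1$ and $H_2$. On a collar between them use a homotopy of volume zero, which exists because $\psi_1,\psi_2\in\mathcal G$. The resulting map $M'\to M$ has volume one. $\square$

## Section 4. Degree one maps which raise the Heegaard genus

**Theorem 4.1.** *There are closed hyperbolic 3-manifolds $M_n,N_n$ and degree one maps $M_n\to N_n$ such that*
$$g(N_n)-g(M_n)\to\infty\qquad\text{and}\qquad\limsup_{n\to\infty}\frac{g(M_n)}{g(N_n)}<1 .$$

A *compression body over* a closed connected orientable surface $F$, possibly a sphere, is $F\times I$ with 1-handles attached to $F\times\{1\}$. A compression body over the empty surface is a handlebody.

Say that a closed 3-manifold $N$ is a *chain of width at most $w$* if disjoint closed connected surfaces $F_1,\dots,F_{n-1}$ cut it into pieces $Z_1,\dots,Z_n$ with the following properties:

- $\partial Z_i=F_{i-1}\cup F_i$, where $F_0=F_n=\emptyset$;
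- $Z_i$ has a Heegaard splitting of genus at most $w$ into compression bodies over $F_{i-1}$ and over $F_i$.

This is a generalized Heegaard splitting in the sense of [STh]. Amalgamating it gives a splitting whose genus typically grows with $n$. A surface which is merely mapped into $N$ can do better. If it carries extra handles representing generators of $\pi_1(N)$, then the handles used to cross one piece can be slid into position to cross the next.

**Lemma 4.2.** *If $N$ is a chain of width at most $w$, there is a closed 3-manifold $M$ with a Heegaard splitting of genus $r(N)+w$ and a degree one map $M\to N$.*

*Proof.* Put $r=r(N)$, and stabilize the splitting of each $Z_i$ to genus $w$. Orient the pieces by $N$. Let
$$P_i=Z_i\,\#\,\big(\#_rS^1\times S^2\big)=A_i\cup_{S_i}B_i$$
carry the connected sum of this splitting with the standard one of genus $r$. Thus $S_i$ has genus $r+w$, and $A_i$, $B_i$ are compression bodies over $F_{i-1}$, $F_i$ respectively. The $r$ new handles of $A_i$ and the $r$ new handles of $B_i$ represent the same basis of the new free factor.

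Define $f_i:P_i\to N$ as follows. Collapse $P_i$ to the wedge of $Z_i$ with $r$ circles representing that basis. Map $Z_i$ by inclusion, and send the circles to loops generating $\pi_1(N)$. For any choice of these loops, $f_i$ is the inclusion on $\partial P_i$, and $\operatorname{vol}(f_i)$ is the volume of $Z_i$. Hence
$$\sum_{i=1}^n\operatorname{vol}(f_i)=1.\tag{1}$$

We claim that, after choosing the loops suitably and homotoping the $f_i$ relative to the boundary, there are homeomorphisms $\theta_i:A_{i+1}\to B_i$ for $1\le i<n$ with
$$\theta_i|_{F_i}=\mathrm{id},\qquad f_i\theta_i=f_{i+1}|_{A_{i+1}}.\tag{2}$$

Suppose $f_i$ has been fixed. Take a base point on $F_i$ and put $s=w-\operatorname{genus}(F_i)$. The handles give decompositions
$$\pi_1(B_i)=\pi_1(F_i)*\langle x_1,\dots,x_r,y_1,\dots,y_s\rangle,$$
$$\pi_1(A_{i+1})=\pi_1(F_i)*\langle x'_1,\dots,x'_r,y'_1,\dots,y'_s\rangle,$$
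where the second factors are free and the $x_j,x_j'$ come from the new handles. The elements $f_{i*}(x_j)$ generate $\pi_1(N)$. Choose the loops defining $f_{i+1}$ so that $f_{i+1*}(x_j')=f_{i*}(x_j)$ for all $j$. For each $l$ there is a word $u_l$ in the $x_j$ such that
$$f_{i*}(y_lu_l)=f_{i+1*}(y_l').$$

Start with a homeomorphism $A_{i+1}\to B_i$ which fixes $F_i$ and matches the handles. Then, for each $l$, slide one foot of the handle $y_l$ over the handles $x_j$ as prescribed by $u_l$. This gives a homeomorphism $\theta_i$ fixing $F_i$, with $x_j'\mapsto x_j$ and $y'_l\mapsto y_lu_l$.

The maps $f_i\theta_i$ and $f_{i+1}|_{A_{i+1}}$ agree on $F_i$ and on $\pi_1$. Since $A_{i+1}$ deformation retracts to the wedge of $F_i$ with circles, they are homotopic relative to $F_i$. Extend the homotopy over $P_{i+1}$ relative to its boundary. This achieves (2) and preserves (1), so the claim follows by induction.

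The surface $F_i$ receives opposite boundary orientations from $B_i$ and $A_{i+1}$. So $\theta_i$ reverses orientation, and (2) gives
$$\operatorname{vol}(f_i|_{B_i})+\operatorname{vol}(f_{i+1}|_{A_{i+1}})=0.\tag{3}$$

Orient $S_i$ as part of $\partial A_i$. Then $\theta_i$ restricts to an orientation preserving homeomorphism $S_{i+1}\to S_i$. The composition $\theta:S_n\to S_1$ of these restrictions satisfies $f_1\theta=f_n|_{S_n}$.

Now $A_1$ and $B_n$ are handlebodies of genus $r+w$. Let $M=A_1\cup_\theta B_n$, oriented compatibly with both. Define $f:M\to N$ to be $f_1$ on $A_1$ and $f_n$ on $B_n$. By (3) and (1),
$$\deg f=\operatorname{vol}(f_1|_{A_1})+\operatorname{vol}(f_n|_{B_n})=\sum_{i=1}^n\operatorname{vol}(f_i)=1.\qquad\square$$

This lemma already disproves Conjecture 1.5.

**Example 4.3.** Boileau and Zieschang found a closed Seifert manifold $Y$ with $r(Y)=2$ and $g(Y)=3$ [BZ]. Let $N=Y\#Y\#Y\#Y$. Then $r(N)=8$, and $g(N)=12$ by Haken's additivity theorem. The summing spheres make $N$ a chain of width at most $3$. So a manifold of genus at most $11$ maps to $N$ with degree one. $\square$

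For hyperbolic targets we use three known results. The Heegaard genus of a manifold with boundary is minimized over all partitions of its boundary components.

**(A)** There is an irreducible atoroidal 3-manifold $X$ with connected boundary and $r(X)<g(X)$ [L2, Theorem 1.2]. The manifold constructed there has boundary of genus at least two.

**(B)** Let $Q_1,Q_2$ be irreducible 3-manifolds with incompressible boundary, neither an $I$-bundle. Suppose each has a boundary component of genus $b\ge2$. These components can be glued so that the union has Heegaard genus $g(Q_1)+g(Q_2)-b$ [L1, Corollary 1.6].

**(C)** Suppose $V$ has a Heegaard splitting of genus $m\ge2$ into non-trivial compression bodies, with distance greater than $2m$. Then $V$ contains no essential sphere, disc, annulus or torus [H], [Sch], and $g(V)=m$ [STo].

**Lemma 4.4.** *There are positive integers $\rho,w$ and closed hyperbolic 3-manifolds $N_n$, for $n\ge2$, such that each $N_n$ is a chain of width at most $w$ and*
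$$r(N_n)\le\rho n,\qquad g(N_n)\ge(\rho+1)n+2 .$$

*Proof.* Take $X$ from (A). It contains no incompressible torus. Rank and genus are additive under boundary sums of manifolds with connected boundary, by Grushko's theorem and [CG]. So, after passing to a summand, we may assume that $\partial X$ is incompressible. Its genus $b$ is at least two, since there is still no incompressible torus. Put $\rho=3r(X)$.

As in [L2], we enlarge the gap between rank and genus by taking a boundary sum. Let $W$ consist of three copies of $\Sigma_b\times I$ joined by two 1-handles, so that its outer boundary has genus $3b$. For $j=1,2$, let $C_j$ be a compression body with outer boundary of genus $3b$ and inner boundary consisting of $j$ surfaces of genus two.

Glue the outer boundaries so that $V_j=W\cup C_j$ is a splitting of distance greater than $6b$. This is possible: filling the inner boundaries with handlebodies only enlarges the disc sets, and closed splittings of arbitrarily large distance exist [H]. By (C), $V_j$ has no essential sphere, disc, annulus or torus, and $g(V_j)=3b$.

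Attach copies of $X$ to the three inner boundary components of $W$, one at a time, using (B). The resulting manifold $Z^{(j)}$ has
$$g(Z^{(j)})=3b+3\big(g(X)-b\big)=3g(X)\ge\rho+3 .$$
The union of $W$ and the three copies of $X$ is their boundary sum, and $Z^{(j)}$ is obtained from it by attaching 2-handles. Hence $r(Z^{(j)})\le\rho$.

Form $N_n$ from $n$ blocks in a row, with $Z^{(1)}$ at both ends and $n-2$ copies of $Z^{(2)}$ in between. Glue them one at a time, using (B). Then
$$g(N_n)\ge n(\rho+3)-2(n-1)=(\rho+1)n+2,$$
while van Kampen's theorem gives $r(N_n)\le\rho n$.

Fix a Heegaard splitting of $Z^{(1)}$, and one of $Z^{(2)}$ which separates its two boundary components. Let $w$ be the larger of their genera. Every $N_n$ is a chain of width at most $w$, whatever the maps used to glue the blocks.

It remains to prove hyperbolicity. The manifold $N_n$ is a union of copies of $X$, $V_1$ and $V_2$ along incompressible surfaces of genus at least two. So it is irreducible and Haken. No piece contains an incompressible torus. Every gluing surface has an anannular piece $V_j$ on at least one side, so an incompressible torus could be isotoped off all the gluing surfaces. Hence there is no such torus.

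If $N_n$ were Seifert, the gluing surfaces would be horizontal and $V_1$ would be an $I$-bundle, which it is not. Thurston's hyperbolization theorem now applies. $\square$

*Proof of Theorem 4.1.* Apply Lemma 4.2 to the manifold $N_n$ of Lemma 4.4, and then apply Proposition 3.2 to the resulting domain. Composing the two maps gives a degree one map $M_n\to N_n$, with $M_n$ closed hyperbolic and
$$g(M_n)\le\rho n+w+1,\qquad g(N_n)\ge(\rho+1)n+2 .$$
So $g(N_n)-g(M_n)\ge n+1-w$, and the upper limit of the ratios is at most $\rho/(\rho+1)$. $\square$

Since degree one maps are $\pi_1$-surjective, Theorem 4.1 also answers [RWZ, Question 1.6(B)] in the negative.
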